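# Immersed surfaces and cut-and-paste

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

A singular oriented surface in a 3-manifold can always be traded for an embedded one of no larger genus. Papakyriakopoulos [P] proved this for disks, by his tower construction. Gabai [G, Corollaries 6.18 and 6.23] proved it in all genera, using taut foliations. Later proofs [Pe, La] replace the foliations by other structures, but still rest on sutured manifold hierarchies.

Often a second quantity must be controlled along with the genus. In Dehn surgery it is the number of times the surface meets the cores of the filling tori, and in geometry it is the area. Both play a part in the study of immersed surfaces under Dehn filling [Wu]. Towers give such control for disks and planar domains [MY] and for incompressible surfaces [FHS], and Hass [H] treated surfaces of minimal Thurston norm. In general, Gabai's theorem applied to a link exterior bounds a weighted sum of the genus and the intersection numbers, but it does not bound each of them.

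The natural way to keep both is Dehn's method [D] of cutting the surface along its double curves and regluing. As Kneser noticed, this breaks down at triple points; see also [J]. The oriented regluing always gives an embedded surface, but it may split off spheres and raise the genus of what remains. We show that cut-and-paste does succeed, in every genus, if one may reglue along parts of double curves and turn disks over.

A *surface* in an oriented 3-manifold $M$ is a piecewise smooth map $F:S\to M$ of a compact oriented surface, possibly disconnected. We always assume that $\operatorname{Int}S$ maps into $\operatorname{Int}M$, and that some neighborhood of $\partial S$ is smoothly embedded with image disjoint from the rest of the surface. The surface is *generic* if it is smooth and its only singularities are transverse double curves, triple points and cross-caps. The preimage of the singular set cuts $S$ into *pieces*. A *patchwork* of $F$ is an oriented surface made by regluing some of these pieces, each used at most once; see Section 2. The following is our main theorem.

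**Theorem 4.1.** *Let $F:S\to M$ be a generic surface with no sphere components. Then $F$ has a patchwork $G$ such that*

1. *$G$ does not cross itself, so it is embedded after an arbitrarily small perturbation;*
2. *$G$ has no sphere components, and $\chi(G)\ge\chi(S)$;*
3. *$G$ has the same oriented boundary as $F$, and $[G]-[F]\in H_2(M)$ is a spherical class.*

The proof is elementary. It uses no towers, hierarchies or foliations, and it finds $G$ in a quadratic number of steps. It contains Dehn's lemma and, for closed surfaces, Gabai's theorem that the singular norm equals the Thurston norm. Since $G$ is made of pieces of $F$, it also controls all the secondary quantities at once.

**Theorem 5.1.** *Let $M$ be Riemannian and let $F:S\to M$ be a surface with no sphere components. Let $K_1,\dots,K_m$ be disjoint knots which miss $F(\partial S)$ and meet $F$ transversely at smooth points, and let $\epsilon>0$. Then there is an embedded surface $G$ satisfying (2) and (3) above, with*
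$$\operatorname{Area}(G)\le \operatorname{Area}(F)+\epsilon \qquad\text{and}\qquad |G\cap K_i|\le |F^{-1}(K_i)|\ \text{ for all } i.$$

For Dehn fillings this gives embedded essential surfaces whose genus and number of boundary components are both bounded by those of a given singular surface (Corollary 5.2). It also has a strict form.

**Theorem 5.3.** *Let $F:S\to M$ be a closed branched minimal surface with no sphere components. Suppose $F$ has least area among closed surfaces $F':S'\to M$ with no sphere components, $\chi(S')\ge\chi(S)$, and $[F']-[F]$ spherical. Then the image of $F$ is an embedded minimal surface.*

No incompressibility is assumed here, and $\chi(S)$ need not be extremal in the homology class.

The proof also says how far a singular surface is from an embedded one. Immersed essential surfaces are plentiful, even in non-Haken manifolds [Wu, KM], and they cannot be compressed. It turns out that one extra tube is always enough to undo them.

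**Theorem 5.4.** *Let $M$ be closed and irreducible, and let $F:S\to M$ be a closed surface with no sphere components. Then $F$ can be changed into an embedded incompressible surface, possibly empty, by homotopies, compressions and tubings, during which the Euler characteristic is never less than $\chi(S)-2$. If $M$ is non-Haken, the final surface is empty.*

The idea of the proof is as follows. Regluing along a single double arc removes a crossing, but it may add a tube, and we must then find a compression to pay for it. In Section 2 we introduce two moves which preserve both the topological type of a patchwork and its *fold*, the complex obtained by zipping together double arcs that issue from a common point. The new tube dies in the fold. In Section 3 we show, by a planarity argument in the links of the vertices, that the fold cannot kill anything unless the moves lead to a compression. Theorem 4.1 follows in Section 4, and the applications in Section 5. Section 6 shows that the hypotheses are needed and poses some problems.

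Several ingredients are borrowed. Sliding a branch point along a double arc is classical, and is the basis of Osserman's theorem [O]. The fold is that of Stallings [St], and is the equivalence relation studied by Poénaru [Po]. The rounding argument in Theorem 5.3 follows [MY] and [FHS]. Chambers and Liokumovich [CL] use resolutions of crossings for a related purpose one dimension lower. As far as I know, the combination of these in Section 3 is new.

*Definitions and conventions.* All 3-manifolds are smooth and oriented. A class in $H_2(M)$ is *spherical* if it is a sum of classes of maps of $S^2$. If two surfaces have the same oriented boundary, their difference is a cycle, and this is the meaning of $[G]-[F]$. A simple closed curve on a surface is *essential* if it bounds no disk on that surface. Every surface can be approximated by generic ones, with convergence of area, keeping it fixed near $\partial S$ and over any compact set near which it is already generic [Wh].

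## §2. Patchworks and moves

Fix a generic surface $F$, and let $\Sigma\subset \operatorname{Int}M$ be the closure of its set of multiple points. Choose finitely many *vertices* on $\Sigma$, including all triple points and cross-caps, which divide $\Sigma$ into arcs with distinct endpoints. These arcs are the *edges*.

Four half-sheets of $F$ meet along each edge. We call them its *pages*. They divide a neighborhood of the edge into four *wedges*. A small sphere about a vertex $v$ meets $F(S)$ in a 4-valent graph $\Lambda_v$, whose nodes correspond to the edges at $v$.

To form a *patchwork* $G$, choose some of the pieces and orient each of them, in either way. Then glue their pages in pairs along each edge, compatibly with the orientations, leaving no page unglued. The result is a compact oriented surface with a natural map to $M$. In particular $F$ is a patchwork, and so is any component of a patchwork. The orientations of $G$ and $M$ give each piece a positive and a negative side.

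If $G$ uses all four pages of an edge $e$, then $e$ is a *double edge* of $G$, and $G$ contains two copies $e',e''$ of it. The pairings split the part of $\Lambda_v$ used by $G$ into closed curves, called the *circuits* of $G$ at $v$. They correspond to the vertices of $G$ over $v$. Two *strands* pass through the node of each double edge.

A double edge is *crossing* if opposite pages are glued together. Otherwise its two sheets can be pulled apart, and the two wedges between them merge into a *gap*. We call such an edge

- *positive* if both sheets turn their positive sides to the gap,
- *negative* if both turn their negative sides to the gap,
- *parallel* in the remaining case.

Let $c(G)$ be the number of crossing edges.

**Lemma 2.1.** *If $c(G)=0$, then $G$ becomes embedded after a homotopy supported in an arbitrarily small neighborhood of $\Sigma$, with arbitrarily small increase of area.*

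*Proof.* Pull the two sheets apart along each double edge. On a small sphere about each vertex the circuits become disjoint simple closed curves. Span them by disjoint disks in the ball, parallel to disks on the sphere. ∎

At a double edge, two pages induce one orientation on the edge and two induce the other. Hence exactly two pairings are compatible with the orientations. Changing from one to the other is the *switch* at that edge.

Suppose the induced orientations alternate around the edge. Then each wedge sees only positive sides or only negative sides, and these signs alternate. The switch exchanges a positive edge with a negative one. If the induced orientations do not alternate, the switch exchanges a crossing edge with a parallel one. In either case a switch does not affect the kind of any other edge.

A double edge $e$ is *joined at* an endpoint $v$ if $e'$ and $e''$ have the same endpoint over $v$, that is, if both strands lie on one circuit. The switch at $e$ then splits this circuit in two. If $e$ is not joined at $v$, the switch merges two circuits. The *type* of $e$ is the number of endpoints at which it is joined. The switch slits $G$ along $e'\cup e''$ and reglues the lips, so its effect depends on the type.

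- **Type 1.** Here $e'\cup e''$ is an arc. The slit is a quadrilateral hole, and the two pairings close it along its two diagonals. The switch gives a homeomorphic surface, in which $e$ has type 1 again.
- **Type 2.** Here $e'\cup e''$ is a simple closed curve, the *bigon* of $e$. The switch cuts along the bigon and closes the two holes, raising $\chi$ by 2.
- **Type 0.** The switch is the inverse of the last operation. It adds a tube, lowering $\chi$ by 2, and $e$ acquires type 2.

Suppose $e$ is a crossing edge of type 2 whose bigon bounds a disk $D$ in $G$. Cut out $D$, reverse its orientation, and glue it back with $e'$ and $e''$ interchanged. We call this a *flip*. It replaces the pairing at $e$ by a non-crossing one and keeps all other pairings. The result is homeomorphic to $G$, and $e$ still has type 2, with bigon bounding $D$. The two arcs of $\partial D$ have the same image, so $D$ defines a sphere in $M$. The flip changes the homology class by twice this sphere.

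A *move* is either a switch at a non-parallel edge of type 1, or a flip. Moves preserve the homeomorphism type, the oriented boundary, and the homology class modulo spherical classes. They never increase $c$, and a move at a crossing edge lowers it.

For a set $Z$ of double edges, let $G/Z$ be the complex obtained by identifying $e'$ with $e''$ for each $e\in Z$. It does not depend on the pairings at the edges of $Z$. We will use two elementary facts about a single such identification.

(2-1) If the two copies have exactly one endpoint in common, identifying them is a homotopy equivalence.

(2-2) If they have both endpoints in common, identifying them amounts, up to homotopy, to attaching a 2-cell along the loop they form.

Call $Z$ *closed* if it contains every double edge whose copies have a common endpoint in $G/Z$. There is a smallest closed set, obtained from the empty set by adding such edges one at a time. The quotient by this set is the *fold* $\hat G$. A connected patchwork is *sound* if $\pi_1G\to\pi_1\hat G$ is injective.

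**Lemma 2.2.** *If $G'$ is obtained from a connected patchwork $G$ by a move, then $G'$ is sound if and only if $G$ is.*

*Proof.* The edge $e$ of the move is joined at some endpoint in both $G$ and $G'$, so it is identified in both folds. Since $G/\{e\}=G'/\{e\}$, the two folds are equal. The maps from $G$ and $G'$ to $G/\{e\}$ are isomorphisms on $\pi_1$. For a switch this is (2-1). For a flip it is (2-2), since the bigon bounds a disk in both surfaces. ∎

## §3. Folds and compressions

An edge is *compressing* if it has type 2, is not parallel, and has an essential bigon. The switch at such an edge is a compression which does not increase $c$. In this section we show that an unsound patchwork acquires a compressing edge after some moves.

Let $Z$ be a set of negative edges of a patchwork $G$, and let $G_Z$ be the result of switching all of them. Consider the part of $\Lambda_v$ used by $G$. Keep the nodes of $Z$ as 4-valent nodes, and regard the two strands at every other double edge as separate. Pull these strands apart unless the edge is crossing. The connected components of the result are the *$Z$-clusters* at $v$.

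The $Z$-clusters correspond to the vertices over $v$ of $G/Z=G_Z/Z$. In particular, each circuit of $G$ or of $G_Z$ lies in one cluster. Distinct clusters meet on the sphere only at the nodes of crossing edges.

A cluster which does not cross itself is a connected graph embedded in the sphere. Its complementary regions are therefore open disks, each bounded by a single closed walk.

**Lemma 3.1.** *Let $C$ be a $Z$-cluster at $v$ which does not cross itself.*

1. *Each complementary region of $C$ sees only positive sides or only negative sides of $C$. The boundary of a positive region is a circuit of $G$, and the boundary of a negative region is a circuit of $G_Z$.*
2. *Let $e\notin Z$ be a double edge with both strands at $v$ in $C$. Then either $e$ is positive and joined at $v$ in $G$, or $e$ is negative and joined at $v$ in $G_Z$.*

*Proof.* (1) Follow the boundary of a region. The sign of the side facing the region is constant along a strand, because $G$ is oriented. It is also constant as we turn through a wedge at a node of $Z$, because each wedge at a negative edge has a single sign.

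At an edge of $Z$ the gap of $G$ is negative. So $G$ pairs the pages bounding each positive wedge, and $G_Z$ pairs those bounding each negative wedge. At all other edges $G$ and $G_Z$ have the same pairing. This proves (1).

(2) The edge $e$ is not crossing, and its gap lies in a single region $R$. Both strands lie on the boundary of $R$, and both face the gap with the sign of $R$. Now apply (1). ∎

The next lemma says that a crossing between two clusters can be detected on a single pair of circuits.

**Lemma 3.2.** *Let $C_1,C_2$ be distinct $Z$-clusters at $v$, neither of which crosses itself. Let $e\notin Z$ be a negative edge with one strand in each $C_i$, and let $c_i$ be the circuit of $G_Z$ through that strand. If $c_1$ does not cross $c_2$, then $C_1$ does not cross $C_2$.*

*Proof.* Let $R_i$ be the complementary region of $C_i$ containing the gap of $e$. It is negative, so $\partial R_i=c_i$ by Lemma 3.1. By assumption $c_1$ and $c_2$ are disjoint. Near $e$ the circuit $c_2$ lies in $R_1$, so $c_2\subset R_1$. Likewise $c_1\subset R_2$.

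The set $S^2-R_1$ is the union of $C_1$ with its other complementary disks, so it is connected. It contains $c_1$ and misses $c_2=\partial R_2$. Hence it lies in $R_2$. Thus $C_1\subset R_2$, and $C_1$ misses $C_2$. ∎

**Proposition 3.3.** *Let $H$ be a connected patchwork. If no patchwork obtained from $H$ by a sequence of moves (possibly empty) has a compressing edge, then $H$ is sound.*

*Proof.* By Lemma 2.2 we may replace $H$ by any patchwork obtained from it by moves. Choose one with $c$ minimal. All patchworks obtained from this one by further moves have the same value of $c$. For each of them we claim:

(3-1) No crossing edge is joined at either endpoint. Equivalently, no circuit crosses itself.

Indeed, a crossing edge of type 1 could be switched. A crossing edge of type 2 is not compressing, so its bigon bounds a disk and it could be flipped. Either move would lower $c$.

Now switch positive edges of type 1 for as long as there are any. Each switch lowers the number of positive edges, so this stops. Call the result $G$. Then

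(3-2) $G$ has no positive edge of type 1.

Starting from $G$, switch negative edges of type 1 for as long as there are any. Let $e_1,\dots,e_m$ be the edges switched, in order. They are distinct, and they are negative in $G$. Put $Z_i=\{e_1,\dots,e_i\}$ and $G_i=G_{Z_i}$. Then

(3-3) $G_m$ has no negative edge of type 1.

We show by induction on $i$ that no $Z_i$-cluster crosses itself, and that $G\to G/Z_i$ is a homotopy equivalence. For $i=0$ the clusters are the circuits of $G$, and (3-1) applies.

Assume the claim for $i$, and let $e=e_{i+1}$. In $G_i$ this edge is joined at one endpoint $v$ and not at the other endpoint $w$. At $v$ its two strands already lie in one $Z_i$-cluster, so adding $e$ merges nothing there. At $w$ they lie in distinct clusters $C_1,C_2$, since otherwise Lemma 3.1(2) would show that $e$ is joined at $w$ in $G_i$. By (2-1), the map $G/Z_i\to G/Z_{i+1}$ is a homotopy equivalence.

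Let $c_1,c_2$ be the circuits of $G_i$ through the two strands of $e$ at $w$. The switch merges them into one circuit of $G_{i+1}$, so by (3-1) they do not cross. By Lemma 3.2, the new cluster $C_1\cup C_2$ does not cross itself. This completes the induction.

Put $Z=Z_m$ and $K=G/Z=G_m/Z$. The induction shows that each $e_i$ is identified in $\hat G$. Let $Z'$ be the set of double edges outside $Z$ whose copies have a common endpoint in $K$.

Let $e\in Z'$. By Lemma 3.1(2), either $e$ is positive and joined at some endpoint in $G$, or it is negative and joined at some endpoint in $G_m$. By (3-2) or (3-3), it has type 2 in that surface. It is not compressing, so its bigon bounds a disk there. Both $G$ and $G_m$ map to $K$. Hence the copies of $e$ have both endpoints in common in $K$, and they form a null-homotopic loop in $K$.

Identifying the edges of $Z'$ therefore merges no vertices of $K$. So $Z\cup Z'$ is closed, and $\hat G=K/Z'$. By (2-2), the map $K\to\hat G$ is an isomorphism on $\pi_1$. Since $G\to K$ is a homotopy equivalence, $G$ is sound. ∎

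## §4. Removing the crossings

**Theorem 4.1.** *Let $F:S\to M$ be a generic surface with no sphere components. Then $F$ has a patchwork $G$ such that*

1. *$c(G)=0$, so $G$ is embedded after an arbitrarily small perturbation;*
2. *$G$ has no sphere components, and $\chi(G)\ge\chi(S)$;*
3. *$G$ has the same oriented boundary as $F$, and $[G]-[F]\in H_2(M)$ is a spherical class.*

*Proof.* The patchwork $F$ satisfies (2) and (3). Let $G$ be any patchwork satisfying (2) and (3), with a crossing edge $e$. It suffices to find another with fewer crossing edges. Note that a switch changes neither the boundary nor the homology class, since it keeps the oriented pieces.

If $e$ has type 1, or has type 2 and its bigon bounds a disk, make the move at $e$.

If $e$ has type 2 and its bigon is essential, switch $e$. This raises $\chi$ by 2. It creates a sphere only when the component containing the bigon was a torus. In that case delete the sphere, so that $\chi$ is unchanged.

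It remains to treat type 0. Switch $e$ to obtain $G'$, with
$$c(G')=c(G)-1,\qquad \chi(G')=\chi(G)-2.$$
Now $e$ has type 2. Let $H$ be the component of $G'$ containing its bigon. Compressing along this bigon gives back $G$, which has no sphere components. Therefore the bigon is essential, and $H$ is not a torus.

The two copies of $e$ are identified in the fold of $H$, so the bigon is null-homotopic in $\hat H$. Thus $H$ is not sound. By Proposition 3.3, some sequence of moves on $H$ produces a compressing edge. Make these moves and switch that edge.

The last switch raises $\chi$ by 2, and it creates no sphere because $H$ is not a torus. None of these operations changes the pairing at an edge shared with another component of $G'$, and none increases $c$. The result satisfies (2) and (3) and has at most $c(G)-1$ crossing edges. ∎

*Remark 4.2.* The proof is an algorithm. Suppose $\Sigma$ has $n$ edges. The two rounds of switching in Proposition 3.3 take at most $2n$ steps. If $H$ is unsound, they must reach a compressing edge, or a joined crossing edge at which a move lowers $c$. Since $c\le n$ and $c$ never increases, $G$ is found after $O(n^2)$ switches and flips.

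*Remark 4.3.* If $S$ is connected and $\partial S$ is a single curve, the closed components of $G$ have $\chi\le0$. So the component containing the boundary has genus at most that of $S$. This is Dehn's lemma when $S$ is a disk, and Gabai's extension of it in general. If $S$ is closed and $\pi_2(M)=0$, the theorem shows that the singular norm equals the Thurston norm.

## §5. Dehn surgery and least area surfaces

**Theorem 5.1.** *Let $M$ be Riemannian and let $F:S\to M$ be a surface with no sphere components. Let $K_1,\dots,K_m$ be disjoint knots which miss $F(\partial S)$ and meet $F$ transversely at smooth points, and let $\epsilon>0$. Then there is an embedded surface $G$ satisfying (2) and (3) of Theorem 4.1, with $\operatorname{Area}(G)\le\operatorname{Area}(F)+\epsilon$ and $|G\cap K_i|\le|F^{-1}(K_i)|$ for all $i$.*

*Proof.* Perturb $F$ to a generic surface whose singular set misses the knots. We may do this keeping the numbers $|F^{-1}(K_i)|$ and adding at most $\epsilon/2$ to the area. The patchwork of Theorem 4.1 uses each piece at most once, so it has no more area and no more intersections with any $K_i$. Now apply Lemma 2.1. ∎

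Let $W$ be a compact irreducible 3-manifold whose boundary is a torus. Denote by $W(\gamma)$ the Dehn filling along a slope $\gamma$, and by $K$ the core of the filling torus.

**Corollary 5.2.** *Suppose $\pi_2(W(\gamma))=0$. Let $\alpha\in H_2(W(\gamma))$ be represented by a closed surface with no sphere components and Euler characteristic at least $-k$, meeting $K$ transversely in $n$ points. Then one of the following holds.*

1. *$\alpha$ is represented by an embedded surface in $W$ with no sphere components and Euler characteristic at least $-k$.*
2. *$W$ contains a connected embedded essential surface with boundary slope $\gamma$, genus at most $1+k/2$, and at most $n$ boundary components.*

*Proof.* Consider embedded surfaces $G$ representing $\alpha$, with no sphere components and $\chi(G)\ge -k$. By Theorem 5.1 there is one with $|G\cap K|\le n$. Choose $G$ with $|G\cap K|$ minimal, then with $\chi(G)$ maximal, then with the fewest components. If $G$ misses $K$ we have (1). Otherwise let $P=G\cap W$, whose boundary consists of meridians of the filling torus.

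If $P$ had a compressing disk, we could compress $G$ along it and delete any resulting sphere. This keeps the class $\alpha$. It also improves $G$, as follows. If the boundary of the compressing disk bounds a disk in $G$, that disk meets $K$, so $|G\cap K|$ drops. Otherwise $\chi$ rises or a torus component disappears. Hence $P$ is incompressible.

Take a component of $P$ with nonempty boundary. It is neither a disk nor an annulus, because $G$ has no sphere components. A connected two-sided incompressible surface in an irreducible manifold, with boundary on a torus, is essential unless it is a boundary parallel annulus [Ha, Lemma 1.10]. So this component is essential. It caps off to a component of $G$, whose Euler characteristic is at least $-k$. ∎

The genus bound in this corollary follows from Gabai's theorem. The simultaneous bound on the number of boundary components is the new part.

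For the next theorem we use two standard facts.

- A least area surface in a 3-manifold has no true interior branch points [O, Gu]. Thus each point has a neighborhood which is mapped onto an embedded minimal disk, as a diffeomorphism or a branched covering.
- Two embedded minimal disks through a point either agree near that point or meet transversely along an arc arbitrarily near it [MY, FHS].

**Theorem 5.3.** *Let $F:S\to M$ be a closed branched minimal surface with no sphere components. Suppose $F$ has least area among closed surfaces $F':S'\to M$ with no sphere components, $\chi(S')\ge\chi(S)$, and $[F']-[F]$ spherical. Then the image of $F$ is an embedded minimal surface.*

*Proof.* Suppose not. By the two facts above, $F$ is finite-to-one and two of its sheets meet transversely along an arc $a$. We may assume that $a$ misses the images of the branch points.

Near a point of $a$, the surface consists of finitely many embedded disks $D_1,\dots,D_r$, some of which may have the same image. Let $D_1,D_2$ be the two transverse sheets. Each $D_i\cap a$ is closed in $a$. So after passing to a subarc, each $D_i$ either contains $a$ or is disjoint from it. Fix a compact subarc $a_0$ of the interior of $a$. Below, $C$ and $b$ denote positive constants independent of the small number $\delta>0$.

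Push each $D_i$ with $i\ge3$ and $D_i\supset a$ along its normal by $\delta\phi_i$. Here $\phi_i$ is a fixed compactly supported function equal to 1 near $a_0$. Since $D_i$ is minimal, this adds at most $C\delta^2$ to the area. The $\delta/2$-neighborhood of $a_0$ now meets only $D_1$ and $D_2$.

Next make the surface generic, without changing it over the $\delta/4$-neighborhood $U$ of $a_0$, and adding at most $\delta^2$ to the area. Choose the vertices so that $a_0$ is an edge. Let $G$ be the patchwork given by Theorem 4.1.

Each of the four pages of $a_0$ contains a strip in $U$ of width comparable to $\delta$ and area at least $b\delta$. If $G$ omits one of these pages, it omits that strip.

Otherwise $a_0$ is a non-crossing double edge of $G$. Then $G$ contains a strip of $D_1$ and a strip of $D_2$ glued along $a_0$, at an angle bounded away from $\pi$ independently of $\delta$. Cutting this corner, to a depth comparable to $\delta$ along the middle half of $a_0$, saves area at least $b\delta$, after decreasing $b$ if necessary.

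In either case we obtain an admissible surface of area at most
$$\operatorname{Area}(F)+(C+1)\delta^2-b\delta .$$
For small $\delta$ this contradicts the choice of $F$. ∎

A *compression* of a singular surface cuts it along an essential simple closed curve that is null-homotopic in $M$, caps off both sides with a null-homotopy, and deletes any resulting sphere. A *tubing* is the inverse of a compression in which no sphere arises. Surfaces which differ by a homeomorphism of the domain are regarded as the same.

**Theorem 5.4.** *Let $M$ be closed and irreducible, and let $F:S\to M$ be a closed surface with no sphere components. Then $F$ can be changed into an embedded incompressible surface, possibly empty, by homotopies, compressions and tubings, during which the Euler characteristic is never less than $\chi(S)-2$. If $M$ is non-Haken, the final surface is empty.*

*Proof.* Make $F$ generic and follow the proof of Theorem 4.1. A move changes the map only on a disk. Since $\pi_2(M)=0$ by the sphere theorem, each move is a homotopy. A switch at an essential bigon is a compression, and a switch of type 0 is a tubing. In that proof each tubing is followed by homotopies and then a compression which raises $\chi$ by 2, before any further tubing.

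We arrive at an embedded surface with $\chi\ge\chi(S)$. Compress it along embedded disks, deleting spheres, until it is incompressible. In a non-Haken manifold nothing is left. ∎

## §6. Sharpness and some problems

None of the main hypotheses can be dropped, and the number 2 in Theorem 5.4 cannot be lowered.

**Theorem 6.1.** (i) *Theorem 4.1 fails for non-orientable surfaces with $\mathbb Z_2$ coefficients, and the loss in Euler characteristic can be arbitrarily large.*

(ii) *Theorem 4.1 fails if the interior of the surface may meet its boundary.*

(iii) *Theorem 5.4 fails if tubings are not allowed.*

*Proof.* (i) Let $M=L(2k,1)$ with $k\ge2$. Map $\mathbb{RP}^2$ to $M$, sending the generator of its fundamental group to the element of order two. A generator of $H^2(M;\mathbb Z)$ is the Chern class of a faithful character of $\pi_1M$, so it pulls back to the generator of $H^2(\mathbb{RP}^2;\mathbb Z)$. Hence the map represents the nonzero class of $H_2(M;\mathbb Z_2)$.

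An embedded surface in this class has a non-orientable component. By Bredon and Wood [BW], every closed non-orientable surface embedded in $M$ has Euler characteristic at most $2-k$. So an embedded representative with no sphere components has $\chi\le2-k$.

(ii) A nontrivial knot in $S^3$ bounds a singular disk but no embedded one.

(iii) A closed non-Haken hyperbolic manifold contains a closed $\pi_1$-injective surface [KM]. This surface admits no compression, and it is not homotopic to an embedding. ∎

Orientability enters the proof in Lemma 3.1. The signs allow the regions of a cluster to be read off from just two patchworks, $G$ and $G_Z$.

There are two natural extensions which the method does not give. The first concerns surfaces whose boundary curves cross on $\partial M$, such as immersed surfaces with several boundary slopes on one torus. A switch along an edge ending on $\partial M$ may raise $\chi$ by only 1, which does not pay for a tube.

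**Problem 6.2.** *Does Theorem 4.1 hold for proper surfaces with singular boundary, if the boundary may be reglued and boundary parallel disks are excluded along with spheres?*

The second concerns families. The patchwork in Theorem 4.1 depends on many choices, and we have no way to make them continuously.

**Problem 6.3.** *Is there a constant $C$ such that a homotopy of singular surfaces of Euler characteristic at least $-k$, between two embedded surfaces, can always be replaced by a sequence of isotopies, compressions and tubings of embedded surfaces of Euler characteristic at least $-k-C$?*
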